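\documentclass[oneside]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\Qbar}{\overline{\mathbb Q}}
\newcommand{\Zbar}{\overline{\mathbb Z}}
\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cG}{\mathcal G}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\dR}{\mathrm{dR}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Aut}{Aut}
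\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[The genus of curves with complex multiplication]{A polynomial bound for the genus of curves with complex multiplication}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $C$ be a curve of genus $g\geq 2$ whose Jacobian has complex multiplication. Let $F$ be the Galois closure of the reflex field, and let $d$ be the degree of the compositum of $F$ with the field of moduli of $C$. If $F$ is abelian, we deduce from the zero-free half-plane for Dirichlet $L$-functions that $g\leq d^A$ for an absolute constant $A$. The same holds for every $F$ whose zeta function has no zeros in a fixed half-plane $\operatorname{Re}s>\beta$ with $\beta<1$. Nothing is assumed about the number of simple factors of the Jacobian, their multiplicities, or the endomorphism ring. The Fermat curves show that only the exponent can be improved. We apply the bound to the question of Ekedahl and Serre on completely decomposable Jacobians.
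\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}

An abelian variety with complex multiplication (CM) can have very large dimension and still be defined, together with its endomorphisms, over a very small field. The powers of $y^2=x^3+x$ over $\Q(i)$ are an example. The familiar CM Jacobians of large dimension look different. For instance, the Fermat curve of prime degree $\ell$ has genus $(\ell-1)(\ell-2)/2$, and its complex multiplication requires the field $\Q(\zeta_\ell)$, of degree about $\sqrt{2g}$.

Whether a Jacobian can resemble the first example is part of a well-known problem of Ekedahl and Serre \cite{ES93}.

\begin{question}\label{q:ES}
Is the genus of a complex curve bounded, if its Jacobian is isogenous to a product of elliptic curves?
\end{question}

The largest known genus is $1777$ \cite{Auf26}. The Jacobians isogenous to a power of one CM elliptic curve are exactly those of maximal Picard number, and Beauville \cite{Bea14} gives examples of genus up to $10$. The comparison with the Fermat curves leads to a quantitative problem, which concerns all CM Jacobians.

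\begin{question}\label{q:degree}
How large can the genus of a curve with CM Jacobian be, in terms of the degree of a field of definition of the curve and of its complex multiplication? Is it polynomially bounded?
\end{question}

Over a fixed finite field, the analogue of Question~\ref{q:ES} was answered by Serre \cite{Ser97}. Kukulies \cite{Kuk10} treated powers of a fixed non-isotrivial elliptic curve over a function field. Over number fields, the closest earlier work is that of Chen, Lu, and Zuo \cite{CLZ17}. They bound the genus of curves over fields of bounded degree in two situations: the Jacobian is isogenous to a power of a CM elliptic curve over that field, or it admits an isogeny of bounded degree to a product of such curves. They also consider CM factors whose dimensions and fields of definition are bounded in advance. The finiteness theorems of Tsimerman \cite{Tsi18} and of Orr and Skorobogatov \cite{OS18} concern one dimension at a time. So does the recent preprint \cite{Che26} on the Coleman--Oort conjecture.

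\textbf{Main results.} By a \emph{CM curve} we mean a smooth projective curve $C/\Qbar$ of genus $g\geq2$ whose Jacobian has CM. We write $k_C$ for its field of moduli and $F_C$ for the Galois closure of the reflex field of its Jacobian. For a number field $M$ and $1/2\leq\beta<1$, consider the condition
\begin{itemize}
\item[$(\mathrm Z_\beta)$] the Dedekind zeta function $\zeta_M(s)$ has no zero with $\operatorname{Re}s>\beta$.
\end{itemize}

\begin{theorem}\label{t:general}
There is a constant $A_1=A_1(\beta)$ with the following property. Let $C$ be a CM curve, and let $M$ be a CM field which contains the reflex field and satisfies $(\mathrm Z_\beta)$. Then
$$
g\leq\bigl([Mk_C:\Q]\cdot\log\Delta_M\bigr)^{A_1}.
$$
\end{theorem}

Here $\Delta_M$ is the absolute value of the discriminant. The simple factors of the Jacobian are unrestricted, and the Jacobian itself may be simple. For $M=F_C$ the discriminant can be removed.

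\begin{theorem}\label{t:galois}
There is a constant $A_2=A_2(\beta)$ such that $g\leq[F_Ck_C:\Q]^{A_2}$ for every CM curve $C$ for which $F_C$ satisfies $(\mathrm Z_\beta)$.
\end{theorem}

The main theorem of the preprint \cite{OAI26} states that no Dirichlet $L$-function vanishes for $\operatorname{Re}s>7/8$. Thus all abelian fields satisfy $(\mathrm Z_{7/8})$. This is the only use that we make of that work.

\begin{theorem}\label{t:abelian}
There is an absolute constant $A$ such that $g\leq[F_Ck_C:\Q]^{A}$ for every CM curve $C$ for which $F_C/\Q$ is abelian.
\end{theorem}

The Fermat curves show that $A\geq2$. We record two consequences.

\begin{corollary}\label{c:endo}
Let $C/\Q$ be a CM curve, and let $K$ be the field of definition of the endomorphisms of its Jacobian. If $F_C$ is abelian, then $[K:\Q]\geq g^{1/A}$. Under the generalized Riemann hypothesis, a bound of this form holds for every CM curve over $\Q$.
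\end{corollary}

\begin{corollary}\label{c:ES}
Suppose that the Jacobian of $C$ is isogenous over $\Qbar$ to a product of CM elliptic curves, which have $\nu$ distinct CM fields. Then $g\leq(2^\nu[k_C:\Q])^A$. In particular, such a curve over $\Q$ involves at least $A^{-1}\log_2g$ distinct CM fields.
\end{corollary}

Thus Question~\ref{q:degree} has a positive answer for abelian CM. For other CM fields our answer depends on $(\mathrm Z_\beta)$; see \cite{Liu26} for announced results on zero-free half-planes over general number fields, which we do not use. We do not settle Question~\ref{q:ES}, even for CM factors, since the bound in Corollary~\ref{c:ES} depends on $\nu$ and $k_C$.

As in \cite{Kuk10} and \cite{CLZ17}, we play an upper bound for the height of the Jacobian against the nodes that point counting forces on the reductions of the curve. The difficulty is that the endomorphism ring can be far from maximal. Its conductor can be divisible by all the primes at which point counting is useful, and the nodes at those primes can then be very thin.

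In \S\ref{s:moduli} we show that the Faltings height of a putative counterexample is nevertheless at most $g^{1+o(1)}$. In \S\ref{s:stable} we prove two local results on arbitrary curves of compact type. The first says that the periods across a separating node have large rank and decay rapidly. The second counts the thin nodes in terms of the action of inertia. In \S\ref{s:inert} we combine them with the product formula, and find that most of the genus lies behind thick nodes. The resulting lower bound for the height gives a contradiction in \S\ref{s:proofs}.

\textbf{Notations and terminology.} We fix $\Qbar\subset\C$. The stable Faltings height is denoted by $h$; its usual normalizations differ by a constant times the dimension, which will not matter. Euler's function is $\varphi$. To prove Theorem~\ref{t:general} it suffices to show that there is no sequence of pairs $(C,M)$ as in its statement such that
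\begin{itemize}
\item[(H)] $g\to\infty$, and both $d=[Mk_C:\Q]$ and $\log\Delta_M$ are $g^{o(1)}$.
\end{itemize}
A statement made under (H) refers to the terms of such a sequence with $g$ large. We often use that an integer of size $g^{O(1)}$ has $g^{o(1)}$ divisors.

\section{Fields of moduli of CM Jacobians}\label{s:moduli}

Let $(C,M)$ be as in Theorem~\ref{t:general}, and put $d=[Mk_C:\Q]$. In this section we use the isomorphisms between the Jacobian and its Galois conjugates to control its endomorphism ring and its height.

\subsection{Isomorphisms between conjugates}\label{s:iso}

Let $(J,\lambda)$ be the Jacobian with its principal polarization. Put $\Lambda=H_1(J(\C),\Z)$, $\widehat\Lambda=\Lambda\otimes\widehat\Z$, and $V=\Lambda\otimes\Q$. Let $\dagger$ be the Rosati involution of $\End^0(J)$. The centre $Z$ of $\End^0(J)$ is a product of CM fields, and $\End^0(J)=\End_Z(V)$. Write $\Sigma=\Hom(Z,\Qbar)$, so that $|\Sigma|\leq2g$, and put $\Lambda'=\cO_Z\Lambda$.

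Let $\eta\in\Sigma$, and let $\iota\colon M\to\Qbar$ be the restriction of $\sigma\in\Gal(\Qbar/\Q)$. Put $a(\eta,\iota)=1$ if $\sigma^{-1}\eta$ occurs in $\operatorname{Lie}J$, and $a(\eta,\iota)=0$ otherwise. Each $a(\eta,\cdot)$ is a CM type of $M$. Distinct $\eta$ give distinct types, because the types of non-isogenous simple factors are primitive and non-isomorphic. The reflex norm $r\colon M^*\to Z^*$ and its differential $r'\colon M\to Z$ are given by
$$
\eta(r(x))=\prod_\iota\iota(x)^{a(\eta,\iota)},\qquad \eta(r'(x))=\sum_\iota a(\eta,\iota)\,\iota(x).
$$
Let $\Pi_\iota\in Z\otimes\Qbar$ be the idempotent with coordinates $a(\eta,\iota)$. If $(b_i)$ is a basis of $\cO_M$ and $(b_i^*)$ is the dual basis for the trace form, then
\begin{equation}\label{e:Pi}
\Pi_\iota=\sum_i r'(b_i)\otimes\iota(b_i^*),\qquad \Delta_Mb_i^*\in\cO_M .
\end{equation}

We recall the main theorem of complex multiplication \cite{Mil07}, which passes from the simple factors to $J$ by isogeny. Normalize the Artin map so that uniformizers go to geometric Frobenius elements. Let $\sigma\in\Gal(\Qbar/M)$, and let $s$ be a finite id\`ele of $M$ which maps to $\sigma|_{M^{\rm ab}}$. Then there is a unique quasi-isogeny $f_{\sigma,s}\colon J\to{}^\sigma\!J$ such that
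\begin{equation}\label{e:CM}
\sigma(x)=f_{\sigma,s}(r(s)x)\qquad\text{for all }x\in\widehat\Lambda\otimes\Q .
\end{equation}
It follows from \eqref{e:CM} that $f_{\sigma\tau,st}={}^\sigma\!f_{\tau,t}\circ f_{\sigma,s}$ and that ${}^\sigma\!\alpha\circ f_{\sigma,s}=f_{\sigma,s}\circ\alpha$ for $\alpha\in\End^0(J)$. Moreover $f_{\sigma,s}$ respects the polarizations up to a positive rational factor. Hence $f_{\sigma,s}\circ\alpha$ is an isomorphism of principally polarized varieties if and only if $(\alpha,s)$ belongs to the group
$$
\cG=\bigl\{(\alpha,s)\in\End^0(J)^*\times\mathbb A_{M,f}^*\ :\ \alpha^\dagger\alpha\in\Q^*,\ \ \alpha\widehat\Lambda=r(s)\widehat\Lambda\bigr\}.
$$
Let $U$ be the image of $\cG$ in $\mathbb A_{M,f}^*$. It is open. Since $C$ is isomorphic to its conjugates over $Mk_C$, the index $d_0$ of $U$ is at most $d$.

Put $U_0=U\cap\widehat\cO_M^*$, and let $\Gamma$ be the group of those $\alpha$ for which $(\alpha,s)\in\cG$ for some $s\in U_0$. Such an $\alpha$ satisfies $\alpha^\dagger\alpha=1$ and preserves $\Lambda'$, so $\Gamma$ is finite. The subgroup $\cA=\Aut(J,\lambda)$ is normal in $\Gamma$ with abelian quotient. By the theorems of Torelli and Hurwitz, $|\cA|\leq168g$.

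\begin{lemma}\label{l:z}
There are a multiple $n\leq(168g)^3d$ of $2d_0$ and a continuous homomorphism $z$ from $U_0$ to the centre of $\Gamma$ such that $z(s)=\alpha^n$ whenever $s\in U_0$ and $(\alpha,s)\in\cG$.
\end{lemma}

\begin{proof}
The image of $\Gamma$ in $\operatorname{Out}(\cA)$ is abelian, so its exponent $k$ is the order of one of its elements. An automorphism of a finite group has order at most the order of the group \cite{Hor74}. Hence $k\leq|\cA|$.

For $\gamma\in\Gamma$ write $\gamma^k=a\gamma_1$, where $a\in\cA$ and $\gamma_1$ centralizes $\cA$. Commutators lie in $\cA$, so $[\gamma_1^j,x]=[\gamma_1,x]^j$ for all $x\in\Gamma$. Thus, for $n_0=k|\cA|$, the element $\gamma^{n_0}=\gamma_1^{|\cA|}$ is central. It follows that $(\gamma\gamma')^{n_0}$ and $\gamma^{n_0}\gamma'^{n_0}$ differ by a central element of $\Gamma$ which lies in $\cA$. For $n=n_0|\cA|d_0$, the map $\gamma\mapsto\gamma^n$ is therefore a homomorphism to the centre which kills $\cA$. This defines $z$. It is trivial on the open subgroup of those $s$ for which $r(s)$ preserves $\widehat\Lambda$. Finally, $|\cA|$ is even.
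\end{proof}

We obtain a decomposition
$$
V\otimes\Qbar=\bigoplus_\chi V_\chi=\bigoplus_{\eta,\chi}V_{\eta,\chi},
$$
where $Z$ acts on $V_{\eta,\chi}$ through $\eta$, and $z(s)$ acts as $\chi(s)$. Let $m(\chi)$ be the order of a character $\chi$ of $U_0$ which occurs. All its Galois conjugates occur too. So $\varphi(m(\chi))\leq2g$, and $m(\chi)\leq8g^2$.

\subsection{The distance to the maximal order: an entropy bound}

The aim of this subsection is the following result.

\begin{proposition}\label{p:index}
Assume {\rm(H)}. Then:
\begin{enumerate}[i)]
\item uniformly for primes $\ell\leq g^9$, the $\ell$-part of $\Lambda'/\Lambda$ has exponent at most $\exp(g^{o(1)})$;
\item $\log[\Lambda':\Lambda]\leq g^{1+o(1)}$.
\end{enumerate}
\end{proposition}

For each prime $\ell$ we fix an embedding $\Qbar\to\Qbar_\ell$. For $s\in\widehat\cO_M^*$ we put $r_{\eta,\ell}(s)=\eta(r(s_\ell))\in\Zbar_\ell^*$.

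\begin{proof}[Proof of i) of Proposition~\ref{p:index}]
Let $R\subseteq\cO_Z\otimes\Z_\ell$ be the order which preserves $\Lambda\otimes\Z_\ell$. Let $\ell^b$ be the largest power of $\ell$ not exceeding $4g$, and let $x\in\cO_M$. The element $z(\exp(d_0\ell^2x))$ has $\ell$-power order, and so is killed by $\ell^b$. Hence, for $y=nd_0\ell^{b+2}r'(x)$, the element $u=\exp(y)-1$ lies in $R$.

The characteristic polynomial of $u$ on $V$ shows that $u^{2g}\in\ell R$. Since $\ord_\ell(j)-\lfloor j/2g\rfloor\leq b$ for all $j\geq1$, we get $\ell^by=\ell^b\log(1+u)\in R$. By \eqref{e:Pi}, we have $\delta\Pi_\iota\in R\otimes\Zbar_\ell$ for all $\iota$, where $\delta=nd_0\ell^{2b+2}\Delta_M$.

We now use a standard form of the Sauer--Shelah argument. Every integer-valued function on a set $X\subseteq\{0,1\}^N$ is given by an integer polynomial of degree at most $\log_2|X|$. Indeed, let $X_0,X_1\subseteq\{0,1\}^{N-1}$ be the two slices of $X$. The function can be written as $f+x_Nf'$. Here $f'$ is prescribed only on $X_0\cap X_1$, which has at most $|X|/2$ elements, and $f$ is then prescribed on $X_0\cup X_1$. The claim follows by induction on $N$.

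The $\Pi_\iota$ embed $\Sigma$ in a cube. So $\delta^{\lfloor\log_22g\rfloor}\cO_Z\subseteq R$, which proves $i)$.
\end{proof}

For $ii)$ we need to know that the $r_{\eta,\ell}$ remain distinct modulo most primes, even after raising them to a large power.

\begin{lemma}\label{l:separate}
Consider odd primes $\ell$ which are unramified in $M$.
\begin{enumerate}[i)]
\item If $\eta\neq\eta'$, then the reduction of $r_{\eta,\ell}/r_{\eta',\ell}$ has order at least $\ell-1$.
\item Fix $\varepsilon>0$, and let $1\leq N\leq g^4$. For all but $g^{o(1)}$ primes $\ell>g^\varepsilon$, none of these orders divides $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
On a suitable factor $\F_{\ell^f}^*$ of $(\cO_M/\ell)^*$, the reduced character is $x\mapsto x^{b_1\ell^{f-1}+\dots+b_f}$, where the $b_j\in\{0,\pm1\}$ are not all zero. Extend $(b_j)$ periodically and put $\xi_i=\sum_{j\geq1}b_{i+j}\ell^{-j}$. The order of the character on this factor is the denominator of $\xi_0$. Since $0<|\xi_i|\leq1/(\ell-1)$, we obtain $i)$.

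Suppose that $N\xi_0\in\Z$ and $\ell>g^\varepsilon$, and put $k=\lceil5/\varepsilon\rceil$. We have $\xi_{i+1}=\ell\xi_i-b_{i+1}$. By column operations, every $k\times k$ determinant whose rows have the form $(\xi_i,\dots,\xi_{i+k-1})$ lies in $N^{-1}\Z$. Its absolute value is at most $k!(\ell-1)^{-k}$, so it vanishes when $g$ is large.

Thus $(\xi_i)$ satisfies a rational linear recurrence of order less than $k$. Being periodic, it has a period $f_0$ which depends only on $k$, and so does $(b_j)$. Therefore $\xi_0=B(\ell)/(\ell^{f_0}-1)$, where $B\neq0$ has degree less than $f_0$ and coefficients in $\{0,\pm1\}$. Some cyclotomic factor $\Phi$ of $X^{f_0}-1$ does not divide $B$. Then $\Phi(\ell)$ divides $N$ times the non-zero resultant of $\Phi$ and $B$. There are boundedly many pairs $(\Phi,B)$, so the divisor bound gives $ii)$.
\end{proof}

\begin{proof}[Proof of ii) of Proposition~\ref{p:index}]
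Fix $\varepsilon>0$. Call $\ell$ \emph{exceptional} if $\ell\leq g^\varepsilon$, or $\ell\mid\Delta_M$, or $\ell$ is excluded in Lemma~\ref{l:separate}~$ii)$ for $N=nd_0$. There are at most $g^{\varepsilon+o(1)}$ exceptional primes, and each satisfies $\log\ell=g^{o(1)}$. The proof of $i)$ applies to all such primes. Their total contribution to $\log[\Lambda':\Lambda]$ is thus at most $g^{1+\varepsilon+o(1)}$.

Let $\ell$ be non-exceptional. For $s\in U_0$, the operator $z(s)^{-1}r(s_\ell)^n$ preserves $\Lambda\otimes\Z_\ell$. It acts on $V_{\eta,\chi}$ through $\chi^{-1}r_{\eta,\ell}^n$. Group the pairs $(\eta,\chi)$ into \emph{$\ell$-blocks} according to the reduction of this character. The operators commute, so $\Lambda\otimes\Zbar_\ell$ is the direct sum of its parts $\Lambda_B$ over the $\ell$-blocks $B$.

Since $\ell$ is unramified in $Z$, we have $\Lambda'_B=\bigoplus_\eta e_\eta\Lambda_B$, where the $e_\eta$ are the primitive idempotents. For any choice of $\eta_B\in\Sigma$, the summands with $\eta\neq\eta_B$ generate $\Lambda'_B/\Lambda_B$. So the number $\rho_\ell$ of generators of the $\ell$-part of $\Lambda'/\Lambda$ satisfies
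\begin{equation}\label{e:rho}
\rho_\ell\leq\sum_B\ \sum_{(\eta,\chi)\in B,\ \eta\neq\eta_B}\dim V_{\eta,\chi}.
\end{equation}
If $\rho_\ell>0$, then some block contains $(\eta,\chi)$ and $(\eta',\chi')$ with $\eta\neq\eta'$. The reduction of $r_{\eta,\ell}/r_{\eta',\ell}$ is then killed by $nd_0m(\chi)m(\chi')$. Hence $\ell\leq g^9$ by Lemma~\ref{l:separate}. In view of $i)$, it remains to prove that the sum of the $\rho_\ell$ over the non-exceptional primes $\ell\leq g^9$ is at most $g^{1+o(1)}$.

Join two such primes $\ell$ and $\ell'$ if $\ell'$ divides $|(\cO_M/\ell)^*|$, or conversely. This graph has an orientation with out-degrees $O(d\log g)$, so it can be coloured with $O(d\log g)$ colours. Fix a colour class $S$. For $\ell\in S$, let $\mu_\ell$ be the group of roots of unity of order prime to $\ell$ in $U_0\cap(\cO_M\otimes\Z_\ell)^*$. Choose $(\eta,\chi)$ at random with probability $\dim V_{\eta,\chi}/2g$, and consider the random variables $X_\ell=\chi|_{\mu_\ell}$.

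Two pairs in the same $\ell$-block have the same $X_{\ell'}$ for all $\ell'\neq\ell$ in $S$, because $\mu_{\ell'}$ has order prime to $\ell$. If they also have the same $X_\ell$, then they have the same $\eta$, because $\ell$ is not exceptional. Let $X_\ell^*$ be a most likely value of $X_\ell$ given the other variables. We can then choose the $\eta_B$ so that no pair with $X_\ell=X_\ell^*$ is counted in \eqref{e:rho}.

Write $\mathsf H$ for entropy. A probability distribution $(p_i)$ has entropy at least $-\log\max p_i\geq1-\max p_i$. Together with the chain rule, as in Han's inequality, this gives
$$
\sum_{\ell\in S}\frac{\rho_\ell}{2g}\leq\sum_{\ell\in S}\Pr(X_\ell\neq X_\ell^*)\leq\sum_{\ell\in S}\mathsf H\bigl(X_\ell\mid(X_{\ell'})_{\ell'\neq\ell}\bigr)\leq\mathsf H\bigl((X_\ell)_{\ell\in S}\bigr)\leq\log2g.
$$
We sum over the colours and let $\varepsilon$ tend to $0$.
\end{proof}

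\subsection{The Faltings height}

Tsimerman \cite{Tsi18} bounds the height of one CM type by the sum over all types, at the cost of a factor exponential in $[M:\Q]$. We need the cost to be polynomial, and for this we average over a smaller set.

\begin{proposition}\label{p:height}
Under {\rm(H)}, one has $h(J)\leq g^{1+o(1)}$.
\end{proposition}

\begin{proof}
Let $J'$ be the abelian variety with lattice $\Lambda'$. It is a product of simple abelian varieties with CM by maximal orders, and $h(J)\leq h(J')+\frac12\log[\Lambda':\Lambda]$ by \cite{Fal83}. By Proposition~\ref{p:index}, it suffices to show that $h/\dim$ is at most $g^{o(1)}$ on these factors.

Let $G$ be the Galois group of the Galois closure of $M$. Regard CM types, induced to this field, as functions $a\colon G\to\{\pm1\}$. Colmez \cite[Thm.~0.3]{Cz93} proved that the value $h_0(a)$ of $h/\dim$, for maximal orders, is an affine-linear function of the class function
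$$
\sigma\longmapsto\sum_{x,y\in G}a(x)\,a(y\sigma y^{-1}x).
$$
This function does not change if $a(x)$ is replaced by $a(x^{-1})$. After that replacement, the type of a factor of $J'$ is induced from $M$.

Put $\nu=[M:\Q]/2$, and regard the types of $M$ as vectors $a\in\{\pm1\}^\nu$. By the above, $h_0(a)=\overline h+\sum_{i<j}c_{ij}a_ia_j$, where $\overline h$ is the average of $h_0$. Let $\epsilon$ be the quadratic character of $M$ over its maximal real subfield $M^+$. The averaged Colmez formula \cite{AGHM18,YZ18} reads
$$
\nu\overline h=-\frac12\frac{L'(0,\epsilon)}{L(0,\epsilon)}-\frac14\log\frac{\Delta_M}{\Delta_{M^+}}+O(\nu).
$$
By $(\mathrm Z_\beta)$ and the Borel--Carath\'eodory lemma, $L'(1,\epsilon)/L(1,\epsilon)\ll\log\Delta_M$. The functional equation then gives $\overline h\ll\log\Delta_M$. This settles the case $\nu=1$.

For $\nu\geq2$, change the signs of $\lfloor\nu/2\rfloor$ coordinates of $a$, chosen uniformly at random. This multiplies the expectation of each $a_ia_j$ by $-1/\nu'$, where $\nu'$ is the odd number among $\nu-1$ and $\nu$. By Bost's inequality (see the appendix of \cite{GR14}), $h_0\geq-c$ for an absolute constant $c$. Hence $\overline h-(h_0(a)-\overline h)/\nu'\geq-c$. So $h_0(a)\leq O(d\log\Delta_M)$.
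\end{proof}

\section{Stable curves of compact type}\label{s:stable}

Complex multiplication plays no role in this section. Let $K$ be a complete discretely valued field of characteristic $0$, with algebraically closed residue field of characteristic $p>2$, and with $|p|=1/p$. Let $C/K$ be a curve with a stable model $\cC$ whose special fibre is singular and of compact type. The dual graph is then a tree, and the Jacobian extends to an abelian scheme $\cJ$. Its special fibre $\cJ_s$ is the product of the Jacobians of the components. A node with local equation $xy=s$ has \emph{thickness} $\theta$ if $|s|=p^{-\theta}$.

\subsection{Periods across a node: decay and rank}\label{s:periods}

Fix a node of thickness $\theta$. It divides the special fibre into two sides, of genera $g_1\geq g_2=k$. Accordingly $\cJ_s=J_1\times J_2$. Let $e\in\End(\cJ_s)$ be the projector onto $J_2$.

The space $H^1_\dR(C)$ is the rigid cohomology of $\cJ_s$ \cite{BO83,Ber97}. So $\End^0(\cJ_s)$ acts on it, compatibly with the endomorphisms of the generic fibre. Consider the composition
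$$
q\colon H^0(C,\Omega)\longrightarrow H^1_\dR(C)\stackrel{e}{\longrightarrow}H^1_\dR(C)\longrightarrow H^1(C,\cO).
$$
We give the source and target the norms defined by the dual lattices $H^0(\cC,\omega_\cC)$ and $H^1(\cC,\cO)$.

\begin{proposition}\label{p:periods}
One has:
\begin{enumerate}[i)]
\item $\|\bigwedge^\rho q\|\leq(2/\theta)^\rho\,p^{-\theta\rho^2/8}$ for every $\rho\geq1$;
\item if $p$ and $k$ exceed an absolute constant and $p^{\theta k/2}>4k$, then $\rk q\geq k/200$.
\end{enumerate}
\end{proposition}

We use Coleman's theory of wide open spaces \cite{Col89}. Let $W_1$ and $W_2$ be the tubes of the two sides. They cover $C$, and they meet in the annulus $|s|<|x|<1$, whose end $|x|\to1$ we take to face the first side. On this annulus write $\omega=\sum_ja_j(\omega)x^j\,dx/x$. The next lemma is a $p$-adic form of the classical plumbing expansion of periods.

\begin{lemma}\label{l:residue}
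For $\omega,\omega'\in H^0(C,\Omega)$, the Serre pairing of $q(\omega)$ with $\omega'$ is, up to a fixed sign,
$$
Q(\omega,\omega')=\sum_{j\neq0}\frac{a_j(\omega)\,a_{-j}(\omega')}{j}.
$$
\end{lemma}

\begin{proof}
An Abel--Jacobi map sends $W_1$ into the tube of a translate of $J_1$. The de Rham cohomology of this tube is the rigid cohomology of the translate, on which $e$ is constant. Hence $e\omega$ is exact on $W_1$. Likewise $(1-e)\omega$ is exact on $W_2$. In particular $\omega=df$ on the annulus, with $f=\sum_{j\neq0}a_j(\omega)x^j/j$.

The annulus is connected, so a class in $H^1_\dR(C)$ is determined by its restrictions to $W_1$ and $W_2$. Thus $e\omega$ is represented by the forms $0$ on $W_1$ and $\omega$ on $W_2$, together with the function $\pm f$ on the annulus. Its image in $H^1(C,\cO)$ is the class of $\pm f$. This class pairs with $\omega'$ to $\pm\Res(f\omega')$.
\end{proof}

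Choose a radius $t\in(|s|,1)$ no power of which lies in $|K^*|$. A non-zero function or form on the annulus then has a unique term which attains the Gauss norm $\|\cdot\|_t$. We call its index the \emph{slope}. A finite-dimensional space of functions or forms has an orthogonal basis, whose members have distinct slopes. So the number of slopes on such a space equals its dimension.

\begin{lemma}\label{l:slopes}
There are numerical semigroups $S_1$ and $S_2$, with $g_1$ and $g_2$ gaps respectively, such that the slopes on $H^0(C,\Omega)$ are the gaps of $S_1$ and the negatives of the gaps of $S_2$.
\end{lemma}

\begin{proof}
Let $S_1$ be the set of $j\geq0$ such that some analytic function on $W_1$ has slope $-j$. It contains $0$ and is closed under addition. Glue the disc $|x|<1$ to $W_1$ along the annulus. This gives a smooth projective curve of genus $g_1$.

On that curve, the functions which are regular away from $x=0$, with a pole of order at most $N$ there, form a space of dimension at least $N+1-g_1$. The slope of such a function is the number of its zeros minus the number of its poles in $|x|\leq t$, so it lies in $[-N,0]$. Hence $S_1$ has at most $g_1$ gaps. Define $S_2$ in the same way, using $W_2$ and the coordinate $s/x$.

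Suppose that $\omega$ has slope $j\in S_1$. Then for some function $f$ on $W_1$ the form $f\omega$ has slope $0$, and so has non-zero residue. This contradicts the residue theorem on $W_1$. Likewise $-j\notin S_2$. Since there are $g_1+g_2$ slopes, the lemma follows.
\end{proof}

\begin{lemma}\label{l:gaps}
For large $k$, two numerical semigroups with at least $k$ gaps each have at least $k/100$ common gaps in $[1,k]$.
\end{lemma}

\begin{proof}
Put $N=\lfloor k/25\rfloor$. By \cite{EG72}, any $m$ integers in $[1,N]$ with greatest common divisor $1$ generate a semigroup containing all integers above $2N^2/m$. So each of the two semigroups either has fewer than $N/10$ elements in $[1,N]$, or meets $[1,N]$ only in multiples of some prime. In all cases, at least $N/3-2$ integers in $[1,N]$ lie in neither.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:periods}]
A form in $H^0(\cC,\omega_\cC)$ has $|a_j|\leq1$ and $|a_{-j}|\leq|s|^j$ for $j>0$. So the $j$th term of $Q$ has rank at most $1$ and norm at most
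$$
|j|_\infty\,p^{-\theta|j|_\infty}\leq(2/\theta)\,p^{-\theta|j|_\infty/2}.
$$
The absolute values of $\rho$ distinct non-zero integers have sum at least $\rho^2/4$. The Cauchy--Binet formula now gives $i)$.

For $ii)$, note that the gaps of $S_2$ are less than $2k$. So the slope of a holomorphic form exceeds $-2k$ at every admissible radius. Take $t$ between $|s|^{2/3}$ and $|s|^{1/3}$, and put $c=|s|^{1/4}$. Then $\|\omega\|_{ct}\leq c^{-2k}\|\omega\|_t$, and so
$$
|a_{-j}(\omega)|\,t^{-j}\leq c^{\,j-2k}\|\omega\|_t\qquad\text{for }j>0.
$$
For $j>4k$ we have $jc^{\,j-2k}\leq jp^{-\theta j/8}<1$, by hypothesis. Therefore the terms of $Q(\omega,\omega')$ with $|j|_\infty>4k$ are strictly smaller than $\|\omega\|_t\|\omega'\|_t$.

Let $Q_0$ be obtained from $Q$ by deleting the terms with $p\mid j$ and $|j|_\infty\leq4k$. Then $\rk Q\geq\rk Q_0-8k/p$. Let $\mathcal N$ be the set of common gaps of $S_1$ and $S_2$ in $[1,k]$ which are prime to $p$. For $i\in\mathcal N$ choose forms $\omega_i$ and $\omega_i'$ of slopes $i$ and $-i$.

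Every term of $Q_0(\omega_i,\omega'_{i'})$ is strictly smaller than $\|\omega_i\|_t\|\omega'_{i'}\|_t$, except the term $j=i$ when $i=i'$, which attains this bound. Hence the matrix $(Q_0(\omega_i,\omega'_{i'}))$ is invertible. By Lemma~\ref{l:gaps}, $\rk Q\geq k/100-9k/p$.
\end{proof}

\subsection{Inertia on the dual tree: counting thin nodes}

Suppose now that $C$ descends to a complete subfield $L$, and that $K/L$ is cyclic with group $I=\langle\sigma\rangle\times\langle\tau\rangle$. We assume that $\sigma$ has order $N_0$ prime to $p$ and that $\tau^p=1$. The group $I$ acts on the special fibre. It also acts on $H=H^1(C_{\overline K},\Q_\ell)=\bigoplus_YH^1(Y,\Q_\ell)$, where $Y$ runs over the components and $\ell\neq p$.

Let $\pi$ be a uniformizer of $K$. At a node $R$ joining $Y$ and $Y'$ we choose $x,y\in\cO_{\cC,R}$ with $xy=\pi^{n_R}$, which restrict to local parameters on $Y$ and $Y'$ respectively. The \emph{length} of $R$ is $n_R/|I|$. It is the thickness multiplied by the absolute ramification index of $L$.

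\begin{proposition}\label{p:tree}
Put $b=1+2\dim(H/H^\tau)/(p-1)$. For $T>1$, let $u_T$ be the number of eigenvalues of $\sigma$ on $H$ which have order at least $T$. There is a set $\cY$ of components such that:
\begin{enumerate}[i)]
\item the components outside $\cY$ have total genus at most $\frac32\dim(H/H^I)+1+b$;
\item every node on a member of $\cY$ has length at least $\min(1/N_0,\,1/6pb)$;
\item at most $4b+3u_T/\min_{N\geq T}\varphi(N)$ of these nodes have length less than $1/T$.
\end{enumerate}
\end{proposition}

We treat $\tau$ and $\sigma$ separately. Let $\kappa(Y)$ be $2g(Y)-2$ plus the number of nodes on $Y$. By stability, $g(Y)\leq\kappa(Y)$, and $Y$ has at most $3\kappa(Y)$ nodes. Call $Y$ \emph{fixed} if $\tau$ acts trivially on it. Call a node a \emph{frontier node} if it joins a fixed component to a component $Y'$ which is not fixed. At such a node $R$, let $c_R\geq1$ be the order of vanishing of $\tau y/y-1$ on $Y'$. The following lemma is an analogue of the balancing formula for the different in \cite{CTT16}.

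\begin{lemma}\label{l:wild}
The fixed components can be divided into good and bad ones so that:
\begin{enumerate}[i)]
\item $\sum_{Y\ \mathrm{bad}}\kappa(Y)\leq\sum_{R\ \mathrm{frontier}}c_R\leq b$;
\item the order of $\tau$ divides $n_R$ whenever $R$ joins two good components.
\end{enumerate}
\end{lemma}

\begin{proof}
If $\tau=1$, all components are declared good. Otherwise write $\tau\pi/\pi=1+c\pi^{j_0}$, with $c$ a unit and $j_0\geq1$. For a $\tau$-stable component $Y$, let $v_Y$ be its valuation, with $v_Y(\pi)=1$. Put
$$
i(Y)=\min\{v_Y(\tau f-f):v_Y(f)\geq0\},\qquad j(Y)=\min(i(Y),j_0).
$$
Then $v_Y(\tau f/f-1)\geq j(Y)$ for every non-zero rational function $f$. The component is fixed if and only if $i(Y)\geq1$. Call it good if $i(Y)>j_0$, and bad if $1\leq i(Y)\leq j_0$. The Laurent expansion in $x$ shows that, for $0\neq f\in\cO_{\cC,R}$,
\begin{equation}\label{e:concave}
v_{Y'}(f)\leq v_Y(f)+n_R\cdot\ord_R\bigl(\pi^{-v_Y(f)}f|_Y\bigr).
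\end{equation}

Let $Y$ be bad. The map $f\mapsto\pi^{-j(Y)}(\tau f-f)|_Y$ is a derivation which kills $\pi$. So it defines a non-zero rational vector field $D$ on $Y$, regular away from the nodes. At a node $R$ we have $Dx\neq0$. Applying \eqref{e:concave} to $\tau x/x-1$ gives $\ord_RD\geq1+(j(Y')-j(Y))/n_R$. Since $D$ has degree $2-2g(Y)$, we find
$$
\kappa(Y)\leq\sum_{R\in Y}\frac{j(Y)-j(Y')}{n_R}.
$$
For a good component, the right side is non-negative. Sum it over all fixed components. The nodes between two fixed components cancel. At a frontier node we have $j(Y')=0$, and \eqref{e:concave} applied to $\tau y/y-1$, with $Y$ and $Y'$ exchanged, gives $j(Y)\leq n_Rc_R$. This proves the first inequality in $i)$.

Let $Y'$ be a non-fixed component with a frontier node, and put $u=\dim H^1(Y')-\dim H^1(Y')^\tau$. By the Riemann--Hurwitz formula, the sum of $c_R+1$ over the frontier nodes of $Y'$ is at most $2-2g(Y'/\tau)+u/(p-1)$. If $u>0$, then $u\geq p-1$, and so $\sum c_R\leq2u/(p-1)$. If $u=0$, then $Y'$ is rational, $\tau$ has one fixed point on it, and $\sum c_R=1$. In that case $\tau$ permutes $p$ subtrees attached to $Y'$. Each has positive genus, so together they contribute at least $2(p-1)$ to $\dim(H/H^\tau)$. The parts of $H$ used for different $Y'$ are independent. This completes $i)$.

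Finally, let $R$ join two good components, and put $f=\tau x/x-1$ and $f'=\tau y/y-1$. Both are divisible by $\pi^{j_0}$ in the normal ring $\cO_{\cC,R}$. The quotients vanish on $Y$ and on $Y'$ respectively, hence at $R$. The identity $(1+f)(1+f')=(1+c\pi^{j_0})^{n_R}$ now shows that $p\mid n_R$.
\end{proof}

\begin{lemma}\label{l:tame}
The $\sigma$-stable components on which $\sigma$ has order at least $T$ contain in total at most $3u_T/\min_{N\geq T}\varphi(N)$ fixed points of $\sigma$.
\end{lemma}

\begin{proof}
Let $\sigma$ act on $Y'$ with order $N\geq T$ and with $t\geq1$ fixed points. Suppose first that $g(Y')>0$. Each primitive $N$th root of unity occurs in $H^1(Y')$ with multiplicity $2g(Y'/\sigma)-2+t'$, where $t'\geq t$ is the number of branch points. If the quotient is rational, then $t'\geq3$. So the multiplicity is always at least $t/3$.

If $Y'$ is rational, then $t=2$. Some node of $Y'$ then has an orbit of size $N$. The cohomology of the $N$ subtrees behind this orbit is induced from a non-zero representation of $\langle\sigma^N\rangle$. It therefore contains at least $\varphi(N)$ eigenvalues of order divisible by $N$.

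In both cases $Y'$ accounts for at least $t\varphi(N)/3$ of the $u_T$ eigenvalues. The parts of $H$ used for different $Y'$ are independent.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:tree}]
Let $\cY$ consist of the good components on which $\sigma$ acts trivially. Consider an $I$-orbit of components on which $I$ does not act trivially. By the Riemann--Hurwitz formula, the invariants make up at most two thirds of its cohomology. The only exception is an $I$-stable elliptic curve on which $I$ acts by translations. There is at most one of these, since no node on it is fixed by $I$. With Lemma~\ref{l:wild}, this gives $i)$.

Let $R$ join $Y\in\cY$ to $Y'$, and let $N$ be the order of $\sigma$ on $Y'$. The residue of $\sigma\pi/\pi$ is a primitive $N_0$th root of unity $\zeta$. From $xy=\pi^{n_R}$ we see that $\sigma$ acts on the cotangent line of $Y'$ at $R$ by $\zeta^{n_R}$. Hence $N_0\mid Nn_R$, and the length is at least $1/pN$. There are three cases.
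\begin{itemize}
\item If $Y'$ is good, then $|I|$ divides $Nn_R$ by Lemma~\ref{l:wild}. So the length is at least $1/N\geq1/N_0$.
\item If $Y'$ is bad, then $N\leq6\kappa(Y')\leq6b$. Indeed, the quotient by $\sigma$ of $Y'$ minus its nodes is a punctured hyperbolic orbifold, so its Euler characteristic is at most $-1/6$.
\item If $R$ is a frontier node, choose a local parameter on $Y'$ on which $\sigma$ acts linearly. Since $\sigma$ and $\tau$ commute, $N$ divides $c_R$. So $N\leq b$.
\end{itemize}
This proves $ii)$. By Lemma~\ref{l:wild}, at most $4b$ nodes fall under the last two cases. In the first case, a node of length less than $1/T$ has $N>T$. So $iii)$ follows from Lemma~\ref{l:tame}.
\end{proof}

\section{Reduction at inert primes}\label{s:inert}

We return to the notation of \S\ref{s:moduli}. Since $J$ has potentially good reduction everywhere, all stable reductions of $C$ are of compact type. For a finite place $v$ of $\Qbar$, put
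$$
w(v)=\frac1g\sum_R\theta_R\,g_R(g-g_R).
$$
Here $R$ runs over the nodes of the stable reduction at $v$, the number $\theta_R$ is the thickness of $R$, and $g_R$ is the genus of one of its sides. Call a prime $\fp$ of $M$ \emph{inert} if $\fp=\overline\fp$ and $\fp$ has residue degree $2$ over a prime $p$ which is unramified in $M$. The goal of this section is the following result.

\begin{proposition}\label{p:w}
Assume {\rm(H)}, and put $P=g^{0.45}$. There are at least $Pg^{-o(1)}$ primes $p\in(P,2P]$ which lie below an inert prime $\fp$ such that $w(v)\geq g^{0.557}$ for every place $v$ above $\fp$.
\end{proposition}

\subsection{A model with little ramification}

A given model of $C$ may be highly ramified merely because it has been twisted by automorphisms. We construct a better one by Weil descent.

\begin{lemma}\label{l:model}
Let $v$ lie above an inert prime $\fp$. Let $H\subseteq\cO_{M,\fp}^*$ be an open subgroup of index $e_0$, whose order as a profinite group is prime to $n$. Then:
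\begin{enumerate}[i)]
\item $z(H)$ is cyclic, of order dividing $(p+1)p^j$ for some $j$;
\item $C$ has a model over a totally ramified extension $L/M_\fp$ of degree at most $2e_0$, for which inertia acts on $V\otimes\Q_\ell$, $\ell\neq p$, with image $z(H)$;
\item every component of the stable reduction at $v$ has genus at most $p^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $d_0\mid n$, we have $H\subseteq U_0$. The two $p$-adic embeddings of $M$ which induce $\fp$ are complex conjugate, so each type $a(\eta,\cdot)$ contains exactly one of them. Hence $r(x)=x$ for $x\in\Q_p^*\subset M_\fp^*$. In particular $z$ is trivial on $\Z_p^*$. As $\cO_{M,\fp}^*/\Z_p^*\simeq\Z/(p+1)\times\Z_p$, we obtain $i)$.

The $n$th power map is an automorphism of $H$. So we can define a homomorphism $\alpha$ on $p^\Z\times H\subset M_\fp^*$ by $\alpha(p^ju^n)=p^jz(u)$. It satisfies $(\alpha(s),s)\in\cG$.

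Let $L_0/M_\fp$ be the class field of $p^\Z\times H$, which is totally ramified of degree $e_0$. For $\sigma$ in the Weil group of $L_0$, let $s\in p^\Z\times H$ correspond to it under local reciprocity, and put $\mu_\sigma=f_{\sigma,s}\circ\alpha(s)$. By \S\ref{s:iso}, the $\mu_\sigma$ are isomorphisms of polarized varieties, and $\mu_{\sigma\tau}={}^\sigma\!\mu_\tau\circ\mu_\sigma$.

Over a finite extension where $(J,\lambda)$ and its endomorphisms are defined, $\sigma\mapsto\mu_\sigma$ is a continuous homomorphism to $\cA$. It is thus trivial on an open subgroup of finite index. So the $\mu_\sigma$ descend $(J,\lambda)$ to $L_0$. By \eqref{e:CM}, $\sigma$ acts on the $\ell$-adic Tate module of this model as $\alpha(s)^{-1}$.

By the precise form of Torelli's theorem (see Serre's appendix to \cite{Lau01}), the twist of this model by some character of order at most $2$ is the Jacobian of a model of $C$. Let $L=L_0$ if the character is unramified, and let $L$ be the field that it cuts out otherwise. Since $H$ has odd order, $ii)$ follows.

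Over a further totally ramified extension, with residue field $\F_{p^2}$, inertia acts trivially and Frobenius acts as the scalar $\pm p$. There $C$ has stable reduction, and Frobenius preserves each component $Y$ of positive genus. Then $0\leq|Y(\F_{p^4})|=p^4+1-2g(Y)p^2$, which gives $iii)$.
\end{proof}

\subsection{Nodes with two large sides: the product formula}

The projector attached to a node has bounded size at infinity. Goren and Lauter \cite{GL07} use this kind of observation to bound the bad primes of CM curves of genus $2$. We combine it with the decay in Proposition~\ref{p:periods}.

\begin{lemma}\label{l:product}
Assume {\rm(H)}. Let $v$ be a place above $p\leq g$, with $p\to\infty$. Suppose that $C$ has a stable model at $v$ over a field $K\supset M$ as in \S\ref{s:stable}, of absolute ramification index $g^{O(1)}$. Consider a node of thickness $\theta\geq g^{-0.56}$ whose smaller side has genus $k$. Then $k<g^{0.87}$.
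\end{lemma}

\begin{proof}
Suppose that $k\geq g^{0.87}$. Take $e$ and $q$ as in \S\ref{s:periods}, and put $\rho=\rk q$. Since $\theta k\geq g^{0.31}$, Proposition~\ref{p:periods} gives $\rho\geq k/200$.

Let $\Pi\in Z\otimes M$ be the idempotent which projects $H^1_\dR(C)$ onto $H^0(C,\Omega)$. By \eqref{e:Pi}, $\Delta_M\Pi\in\cO_Z\otimes\cO_M$. We work in the algebra $\End^0(\cJ_s)\otimes M$ of operators on $H^1_\dR(C)$. It carries the positive involution $*$ given by the Rosati involution and complex conjugation. Both $e$ and $\Pi$ are self-adjoint idempotents. Put
$$
X=(1-\Pi)e\Pi,\qquad S=X^*X=\Pi e(1-\Pi)e\Pi.
$$
By positivity, $S$ is semisimple and has the same rank as $X$, namely $\rho$. Its characteristic polynomial has coefficients in $M$, and is the same in de Rham and in $\ell$-adic cohomology. Let $c=\Tr\bigwedge^\rho S\in M^*$ be the product of its non-zero eigenvalues. We estimate $c$ at each place of $M$.

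At an infinite place, the eigenvalues of $S$ lie in $[0,1]$. So $|c|\leq1$.

At $\ell\neq p$, the projector $e$ preserves $\Lambda\otimes\Z_\ell$, and $\Delta_M\Pi$ maps $\Lambda\otimes\cO_M$ into $\Lambda'\otimes\cO_M$. So $\bigwedge^\rho\Pi$ and $\bigwedge^\rho(1-\Pi)$ have denominator dividing $\Delta_M^\rho[\Lambda':\Lambda]$. Hence $(\Delta_M^\rho[\Lambda':\Lambda])^3c$ is integral outside $p$. By Proposition~\ref{p:index}, this multiplier is at most $\exp(g^{1+o(1)})$.

At the places above $p$, Proposition~\ref{p:index}~$i)$ gives a positive integer of size at most $\exp(g^{o(1)})$ which multiplies $\Pi$ into $\End(J)\otimes\Z_{(p)}\otimes\cO_M$. So $|c|\leq\exp(g^{1+o(1)})$ at each of them.

At the place below $v$ we can do better. Give $H^1_\dR(C)$ the norm defined by $H^1_\dR(\cJ)$. We have just seen that $\|\Pi\|\leq\exp(g^{o(1)})$. Multiplication by $p$ makes an endomorphism lift across a square-zero thickening killed by $p$ \cite[Lemma~1.1.3]{Kat81}. So $p^je$ lifts to $\cJ\bmod p$ for some $j=O(\log g)$. By the crystalline description of de Rham cohomology \cite{BO83}, it preserves $H^1_\dR(\cJ)$. Thus $\|e\|\leq\exp(g^{o(1)})$. Since $X$ factors through $q$, Proposition~\ref{p:periods} gives
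$$
|c|_v\leq\bigl(\|\Pi\|^3\|e\|\bigr)^\rho\,\|{\textstyle\bigwedge^\rho}q\|\leq\exp(g^{1+o(1)})\,p^{-\theta\rho^2/8}.
$$

As $[M:\Q]=g^{o(1)}$, the product formula yields $\theta\rho^2\leq g^{1+o(1)}$. But $\theta\rho^2\gg g^{1.18}$.
\end{proof}

\subsection{The choice of primes}

For a number field $M'$ satisfying $(\mathrm Z_\beta)$, the explicit formula (see \cite{LO77}) gives
\begin{equation}\label{e:PNT}
\sum_{N\fq\leq x,\ \deg\fq=1}\log N\fq=x+O\bigl(x^\beta(\log x)^2\log(2\Delta_{M'})\bigr).
\end{equation}

\begin{proof}[Proof of Proposition~\ref{p:w}]
Since $\zeta_M/\zeta_{M^+}$ is entire, \eqref{e:PNT} applies to both $M$ and $M^+$. Comparing the two, we see that asymptotically half of the degree one primes of $M^+$ with norm in $(P,2P]$ remain prime in $M$. So at least $Pg^{-o(1)}$ primes $p\in(P,2P]$ lie below an inert prime.

Put $\varepsilon=0.001$ and $T=g^{0.44}$. The \emph{mass} of a set of characters $\chi$ is the sum of the $\dim V_\chi$. Let $\mathcal Q$ consist of the primes which divide $n$, and of the primes $q$ for which the $\chi$ with $q\mid m(\chi)$ have mass at least $g/(\log g)^2$. Each $m(\chi)$ has $O(\log g)$ prime factors, so $|\mathcal Q|\ll(\log g)^3$. We keep only those $p\notin\mathcal Q$ for which:
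\begin{enumerate}[(a)]
\item the $\mathcal Q$-parts of $p-1$ and $p+1$ are at most $g^\varepsilon$;
\item the $\chi$ with $p\mid m(\chi)$ have mass at most $g^{1+\varepsilon}/P$;
\item the $\chi$ with $\gcd(m(\chi),p+1)\geq T$ have mass at most $g^{1+\varepsilon}/T$.
\end{enumerate}
By Rankin's trick, the number of $p$ which fail (a) is
$$
\ll Pg^{-\varepsilon/4}\prod_{q\in\mathcal Q}(1-q^{-3/4})^{-1}\leq Pg^{-\varepsilon/4}\exp\bigl(O(|\mathcal Q|^{1/4})\bigr)=Pg^{-\varepsilon/4+o(1)}.
$$
A given $\chi$ is counted in (b) for $O(1)$ primes $p$. By the divisor bound, it is counted in (c) for at most $g^{o(1)}P/T$ primes $p$. So at most $Pg^{-\varepsilon+o(1)}$ primes fail (b) or (c). Thus $Pg^{-o(1)}$ primes remain.

Fix one of them, an inert prime $\fp$ above it, and a place $v$ above $\fp$. Let $H\subseteq\cO_{M,\fp}^*$ be the subgroup whose index is the $\mathcal Q$-part of $p^2-1$. Take the model of Lemma~\ref{l:model}, and replace $L$ by the completion of its maximal unramified extension. The absolute ramification index of $L$ is at most $2g^{2\varepsilon}$. The curve acquires stable reduction over a cyclic extension $K/L$ with group $I=z(H)$. The special fibre is singular, since its components have genus at most $p^2\leq4g^{0.9}$.

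If $p^2$ divided $|I|$, the mass in (b) would be at least $p(p-1)$, which is too large. So $|I|$ divides $p(p+1)$, and Proposition~\ref{p:tree} applies. By (b) and (c),
$$
b\ll g^{0.1+\varepsilon},\qquad u_T\leq g^{0.56+\varepsilon}.
$$
The group $I$ acts trivially on $V_\chi$ unless $m(\chi)$ is divisible by one of the $O(\log g)$ prime factors of $p(p+1)$ outside $\mathcal Q$. These $\chi$ have mass $O(g/\log g)$. We conclude that:
\begin{itemize}
\item the members of $\cY$ have total genus $(1-o(1))g$;
\item every node on them has thickness at least $g^{-0.56}$;
\item at most $g^{0.122}$ of these nodes have length less than $1/T$.
\end{itemize}

Call $Y\in\cY$ \emph{isolated} if all its nodes have length at least $1/T$. We claim that the isolated components have total genus at least $g/2$. If not, the other members of $\cY$ have total genus at least $g/3$. There are at most $2g^{0.122}$ of them, and each has genus at most $4g^{0.9}$. So two of them have genus at least $g^{0.87}$. The first node on the path from one to the other contradicts Lemma~\ref{l:product}. This proves the claim.

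Give each edge of the dual tree the thickness of its node. Then $g\,w(v)$ is the sum of $g(Y)g(Y')\operatorname{dist}(Y,Y')$ over the unordered pairs of components. An isolated component is at distance at least $1/(2g^{2\varepsilon}T)$ from every other component. Hence
$$
w(v)\geq\frac1{2g}\cdot\frac g2\cdot\frac{g-p^2}{2g^{2\varepsilon}T}\geq g^{0.557}.\qedhere
$$
\end{proof}

\section{Proofs of the main results}\label{s:proofs}

\subsection{A lower bound for the height}

Let $C$ have stable reduction over a number field $K$. The Noether formula \cite{Fal84,MB89} states that
$$
12[K:\Q]\,h(J)=\omega^2+\sum_{v\nmid\infty}\delta_v\log Nv+\sum_{K\to\C}\bigl(\delta_{\rm Fal}-4g\log2\pi\bigr),
$$
where $\delta_v=\sum_Rn_R$ counts the nodes of the minimal regular model. Wilms \cite{Wil17} proved that $\delta_{\rm Fal}>-2g\log2\pi^4$. Zhang \cite{Zha93} proved that $\omega^2\geq\sum_v\epsilon_v\log Nv$, where $\epsilon_v$ is an invariant of the reduction graph. For a tree it is given by
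$$
\epsilon_v=\sum_R\Bigl(\frac{4g_R(g-g_R)}g-1\Bigr)n_R
$$
(see \cite{Mor98}). Putting these together, we obtain
\begin{equation}\label{e:lower}
3h(J)\geq\sum_p\sum_{v\mid p}\frac{[K_v:\Q_p]}{[K:\Q]}\,w(v)\log p-O(g).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:general}]
Suppose that there is a sequence satisfying (H), and take $K\supset M$ in \eqref{e:lower}. The places above a given inert prime have total weight $2/[M:\Q]=g^{-o(1)}$. So Proposition~\ref{p:w} gives $h(J)\geq g^{1.007-o(1)}$. This contradicts Proposition~\ref{p:height}.
\end{proof}

\subsection{Removing the discriminant}

Suppose that $E^g$ descends to $\Q$ up to isogeny, for a CM elliptic curve $E$. Fit\'e and Guitart \cite{FG18} take reduced norms of the isogenies between conjugates, and find that the class group of the CM field has exponent dividing $g$. A bound on the exponent is too weak for our purpose. We take traces of those isogenies instead.

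\begin{proposition}\label{p:disc}
Let $C$ be a CM curve such that $F=F_C$ satisfies $(\mathrm Z_\beta)$, and put $d=[Fk_C:\Q]$. Then $\log\Delta_F\ll_\beta(d\log g)^7$.
\end{proposition}

\begin{proof}
We use \S\ref{s:iso} with $M=F$. The types $a(\eta,\cdot)$ are distinct, so $F$ is the compositum of the fields $\eta(Z)$. Let $Z_1$ be a field factor of $Z$, and let $V_1$ be the corresponding summand of $V$. Its dimension over $Z_1$ is at most $g$.

By \eqref{e:PNT}, there is a number $x$ with $g^d\leq x\leq(g^d\log\Delta_F)^{O(1)}$ such that more than $g^2$ primes $p\in(x,2x]$ split completely in $F$. For each of them choose $\fp\mid p$. The $d_0$th power of a uniformizer at $\fp$ lies in $U$. So there is $\alpha_\fp\in\End^0(J)$ with
$$
\alpha_\fp\Lambda'=r(\fp)^{d_0}\Lambda',\qquad\alpha_\fp^\dagger\alpha_\fp=p^{d_0}.
$$

The hermitian form $\Tr_{Z_1}(\alpha\alpha'^\dagger)$ on $\End_{Z_1}(V_1)$ is positive definite, and this space has dimension at most $g^2$. Hence two of our elements, say $\alpha_\fp$ and $\alpha_\fq$ with $\fp\mid p$ and $\fq\mid q$, are not orthogonal. Put $t=\Tr_{Z_1}(\alpha_\fp\alpha_\fq^\dagger)\neq0$.

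Let $\fa$ be the $Z_1$-component of the integral ideal $(r(\fp)\overline{r(\fq)})^{d_0}$. Then $t\in\fa$, and every conjugate of $t$ has absolute value at most $g(pq)^{d_0/2}$. So $t\fa^{-1}$ is integral of norm at most $g^d<p$, and is therefore prime to $p$. It follows that $\eta(t)$ has valuation $d_0\,a(\eta,\iota)$ at $\iota\fp$. Thus the conjugates $\eta(t)$ are distinct, and the algebraic integer $t$ generates $Z_1$. Its discriminant gives
$$
\log\Delta_{Z_1}\ll d^3\log x\ll d^4(\log g+\log\log(3\Delta_F)).
$$
The field $F$ is a compositum of at most $\log_2d$ fields of the form $\eta(Z_1)$, and the root discriminant is submultiplicative under composita. Hence $\log\Delta_F\ll d^6(\log g+\log\log(3\Delta_F))$, and the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorems~\ref{t:galois} and~\ref{t:abelian}]
Theorem~\ref{t:general} for $M=F_C$ and Proposition~\ref{p:disc} give $g\ll(d\log g)^{8A_1}$. Since $d\geq2$, this implies Theorem~\ref{t:galois}. If $F_C$ is abelian, its zeta function is a product of Dirichlet $L$-functions, so we may take $\beta=7/8$ by \cite{OAI26}.
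\end{proof}

\subsection{Two applications}

\begin{proof}[Proof of Corollary~\ref{c:endo}]
The field $K$ contains the traces of the elements of $Z$ on $\operatorname{Lie}J$, and these generate the reflex field. As $K/\Q$ is Galois, it contains $F_C$. Now apply Theorem~\ref{t:abelian}, or Theorem~\ref{t:galois} with $\beta=1/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{c:ES}]
Here $F_C$ is the compositum of $\nu$ imaginary quadratic fields. It is abelian of degree at most $2^\nu$, so Theorem~\ref{t:abelian} applies.
\end{proof}

\end{document}
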